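\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\def\K{\mathcal K}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\Pr{\mathbb P}
\def\P{\mathcal P}
\def\Q{\mathcal Q}
\def\W{\mathcal W}
\def\V{\mathcal V}
\def\e{\mathbf e}
\def\Ent{\mathbf H}
\def\1{\mathbf 1}
\def\ep{\epsilon}
\def\mob{\mu_{\mathrm M}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{pro}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Mahler's question: the quantitative theory]{Mahler's question for intrinsic Diophantine approximation on the triadic Cantor set: the quantitative theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the approximations of a typical point of the triadic Cantor set $\K$ by rationals inside $\K$, with the usual reduced denominator as height. For every non-increasing approximating function we obtain an asymptotic formula of Schmidt type. It rests on an explicit asymptotic formula for the number of rationals in $\K$ of bounded denominator. Monotonicity cannot be dropped, and the error term cannot be replaced by a power saving. For the intrinsic denominator, on the other hand, the zero-one law of Tan, Wang and Wu extends to arbitrary approximating functions.
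\end{abstract}
\maketitle

\section{Introduction}

For a Lebesgue typical real number, Khintchine's theorem decides whether there are infinitely many good rational approximations, and Schmidt's theorem \cite{Schmidt} counts them. For reduced fractions, both have versions without monotonicity, due to Koukoulopoulos \& Maynard \cite{KM} and Aistleitner, Borda \& Hauke \cite{ABH} respectively.

Let $\K$ be the triadic Cantor set, $\mu$ the Cantor measure and $\gamma=\log_32$. In 1984 Mahler \cite{Mah} asked how closely points of $\K$ can be approximated by rationals inside $\K$, and by rationals outside it. For unrestricted rationals, the work of Weiss \cite{Weiss} was completed to a Khintchine theorem by B\'enard, He \& Zhang \cite{BHZ}; for dyadic rationals see Chow \& Yu \cite{CY}. Our subject is the first, intrinsic, question.

All fractions are reduced unless stated otherwise. Let $N_q$ be the number of fractions $p/q\in\K$ with denominator $q$, and put
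$$
N(T)=\sum_{q\le T}N_q,\qquad \W(\psi)=\big\{x\in\K:\ |x-p/q|<\psi(q)\ \text{for infinitely many } p/q\in\K\big\}.
$$
Levesley, Salp \& Velani \cite{LSV} gave a metric theory for denominators that are powers of $3$, and Broderick, Fishman \& Reich \cite{BFR} proved a Dirichlet theorem. Fishman \& Simmons \cite{FS} changed the height. If the ternary expansion of $p/q\in\K$ has prelength $\ell$ and period $m$, its \emph{intrinsic denominator} is $q_{\rm int}=3^\ell(3^m-1)$. Define $\W_{\rm int}(\psi)$ like $\W(\psi)$, with $\psi(q_{\rm int})$ in place of $\psi(q)$.

\begin{thm}[Tan, Wang \& Wu, \cite{TWW}]\label{tww}
For non-increasing $\psi$, the measure $\mu(\W_{\rm int}(\psi))$ is $0$ or $1$ according as $\sum_n n2^n\psi(3^n)^\gamma$ converges or diverges.
\end{thm}

Baker \cite{Baker} extended this to self-similar sets; his result for equicontractive systems allows the radius to be any function of $\ell+m$. For Mahler's own set $\W(\psi)$, Theorem \ref{tww} gives only a sufficient condition for full measure. The obstacle is the counting function, for which the published bounds are
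$T^\gamma\log T\ll N(T)\ll T^{2\gamma}$ \cite{RSTW,Sch}. It is conjectured in \cite{BFR} that $N(T)\ll T^{\gamma+\ep}$, and in \cite{TWW} that $N(T)\ll T^\gamma\log T$. Chow, Varj\'u \& Yu \cite{CVY} improved the upper bound for certain other digit sets, and Daviaud \cite{Dav} treated denominators with boundedly many prime factors.

We prove the analogue of Schmidt's theorem in Mahler's original setting. Put
\begin{gather*}
R(x,Q)=\sharp\big\{p/q\in\K:\ q\le Q,\ |x-p/q|<\psi(q)\big\},\\
\Psi(x,Q)=\sum_{q\le Q}N_q\,\mu\big(B(x,\psi(q))\big),\qquad \Psi(Q)=\sum_{q\le Q}N_q\,\psi(q)^\gamma .
\end{gather*}
Thus $\Psi(x,Q)\asymp\Psi(Q)$ uniformly for $x\in\K$.

\begin{thm}\label{t1}
Let $\psi:\N\to(0,1]$ be non-increasing. If $\Psi(Q)$ is bounded, then $R(x,Q)$ is bounded for $\mu$-almost every $x$. Otherwise, for every $A>0$ and $\mu$-almost every $x$,
$$
R(x,Q)=\Psi(x,Q)\Big(1+O\big((\log\Psi(Q))^{-A}\big)\Big)\qquad(Q\to\infty).
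$$
\end{thm}

The next theorem determines the counting function. Let $\mathcal D_m$ be the set of $q\in\N$ for which $(3^m-1)/q$ is an even integer or $(3^m+1)/q$ is an odd integer, and let $\phi$ be Euler's function.

\begin{thm}\label{t2}
One has
$$
N(T)=2\sum_{m\ge1}\Big(\frac23\Big)^m\sum_{q\in\mathcal D_m,\ q\le T}\phi(q)\,2^{\lfloor\log_3(T/q)\rfloor}+O(T^\gamma).
$$
Moreover $\exp((\log\log T)^2)\le T^{-\gamma}N(T)\le\exp((\log T)^{1/3})$ for large $T$.
\end{thm}

So the first of the two conjectures holds and the second does not. The series governing Mahler's question is that of Theorem \ref{tww}, with $N(3^n)$ in place of $n2^n$.

\begin{cor}\label{c1}
Let $\psi$ be non-increasing, and let $f$ be a dimension function with $f(r)/r^\gamma$ monotonic. Then $\mathcal H^f(\W(\psi))$ is $0$ or $\mathcal H^f(\K)$ according as $\sum_nN(3^n)f(\psi(3^n))$ converges or diverges.
\end{cor}

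One would like to strengthen Theorem \ref{t1} by removing monotonicity or by saving a power in the error term. Neither is possible.

\begin{thm}\label{t3}\
\begin{enumerate}
\item There is a positive $\psi$ with $q\psi(q)\to0$, $\sum_qN_q\psi(q)^\gamma=\infty$ and $\mu(\W(\psi))=0$.
\item For $\psi(q)=q^{-1/2}$ and $\mu$-almost every $x$, one has $|R(x,Q)-\Psi(x,Q)|\ge\Psi(Q)^{1-o(1)}$ along a sequence $Q\to\infty$.
\end{enumerate}
\end{thm}

Thus the analogue of the Duffin--Schaeffer conjecture fails for reduced fractions in $\K$. It does hold for the height used in Theorem \ref{tww}.

\begin{thm}\label{t4}
For every $\psi:\N\to[0,\infty)$, the measure $\mu(\W_{\rm int}(\psi))$ is $0$ or $1$ according as $\sum_{\ell\ge0,\,m\ge1}2^{\ell+m}\psi(3^\ell(3^m-1))^\gamma$ converges or diverges.
\end{thm}

Several ideas in the proofs come from earlier work. Bourgain's exponential sum estimate was used to bound periods in \cite{RSTW,Dav}, and the role of the denominators $3^m+1$ was noticed in \cite{RSTW}. Fourier majorants are combined with the divisor bound in \cite{CVY}. The growth of entropy under convolution is due to Lindenstrauss, Meiri \& Peres \cite{LMP}. Lemma \ref{rigid} is a finite form of the rigidity of intersections of self-similar sets studied in \cite{EKM}.

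Section 2 collects the tools. Section 3 bounds the number of denominators that occur in $\K$, and Section 4 identifies those that matter and proves Theorem \ref{t2}. Theorem \ref{t1} and Corollary \ref{c1} are proved in Section 5, and Theorems \ref{t3} and \ref{t4} in Section 6.

\section{Preliminaries}

\subsection{Notation}
We write $\T=\R/\Z$, $\e(y)=e^{2\pi iy}$, and $\|y\|$ for the distance to $\Z$. The functions $\tau$, $\omega$, $\mob$ are the number of divisors, the number of distinct prime factors and the M\"obius function. For a prime $p\ne3$, let $e_p$ and $f_p$ be the orders of $3$ and $9$ modulo $p$. Shannon entropy is denoted by $\Ent$. In bounds, $c$ is a positive constant that may change from line to line.

The digits of $x\in\K$ are $x_1,x_2,\dots\in\{0,2\}$, and $\sigma$ is the shift, so $\sigma x\equiv3x\pmod 1$. Cylinders of order $n$ have measure $2^{-n}$ and are at least $3^{-n}$ apart. One has $\mu(B(x,r))\asymp r^\gamma$ for $x\in\K$ and $r\le1$.

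A rational is \emph{periodic} if its denominator is prime to $3$. In $\K$ this means that its expansion is purely periodic. We write $\E_j$ for the average over a period of $j\mapsto3^jy \bmod 1$.

Put a word of length $\ell\ge1$ in front of a periodic point of $\K$. The denominator is multiplied by $3^\ell$ exactly when the word and the period end in different digits (cf.\ \cite[Section 6]{TWW}). Hence
\begin{equation}\label{pre}
N_{3^\ell q}=2^{\ell-1}N_q\quad(3\nmid q,\ \ell\ge1),\qquad N(T)=\sum_{q\le T,\ 3\nmid q}N_q\,2^{\lfloor\log_3(T/q)\rfloor}.
\end{equation}

The \emph{balanced digits} of $y\in\T$ are the numbers $3y_j-y_{j+1}\in\{0,\pm1\}$, $j\ge0$, where $y_j\in(-\frac12,\frac12]$ represents $3^jy$. A non-zero digit forces $\|3^jy\|\ge\frac16$. Points with the same first $n$ balanced digits are less than $3^{-n}$ apart. For periodic $x,x'\in\K$, the sequence $((x_i-x_i')/2)_i$ depends only on the real number $x-x'$; we call it the \emph{difference string} of $x-x'$.

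The \emph{weight} of a string is its number of non-zero entries. At most $\exp(O(\sqrt\eta\,n))$ strings in $\{0,\pm1\}^n$ have weight at most $\eta n$.

\subsection{Three cited theorems}

\begin{thm}[Bourgain, \cite{Bou}]\label{bou}
For each $\ep>0$ there is $\delta>0$ such that $|\sum_{u\in\Gamma}\e(au/q)|\ll_\ep q^{-\delta}|\Gamma|$ whenever $\Gamma$ is a subgroup of $(\Z/q\Z)^*$ with $|\Gamma|\ge q^\ep$ and $\gcd(a,q)=1$.
\end{thm}

\begin{thm}[Friedlander, \cite{Fri}; see also \cite{AGP}]\label{fri}
Let $u>1/(2\sqrt e)=0.303\ldots$. For large $x$ there are $\gg_u x/\log x$ primes $p\le x$ such that $p-1$ has no prime factor exceeding $x^u$.
\end{thm}

\begin{thm}[Beresnevich \& Velani, \cite{BV}]\label{mtp}
Let $y_i\in\K$ and $r_i\to0$, and let $f$ be a dimension function with $f(r)/r^\gamma$ monotonic. If $\limsup B(y_i,f(r_i)^{1/\gamma})$ has full $\mu$-measure, then $\mathcal H^f(\K\cap\limsup B(y_i,r_i))=\mathcal H^f(\K)$.
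\end{thm}

\subsection{Elementary estimates}

\begin{lem}\label{el}\
\begin{enumerate}
\item If $\omega(a)=o(\log Y)$, in particular if $a\le Y^{O(1)}$, then only $Y^{o(1)}$ integers up to $Y$ are composed of primes dividing $a$.
\item If a set of primes has $O(Y^b)$ members up to $Y$ for all $Y$, then $O_\ep(Y^{b+\ep})$ integers up to $Y$ are composed of its members.
\item Let $0.3\le a\le0.7$. Then $\sum_{f_p=f}p^{-a}\ll f^{1-2a}$. If also $a\ge1-\gamma$, and a set of primes has $\sum p^{\gamma-1}\le\Lambda$ with $\Lambda\ge1$, then it has $\sum p^{-a}\ll\Lambda^{(1-a)/\gamma}$.
\item There are $\ll Q^{O(\sqrt\eta)}$ periodic $y\in\T$ of denominator at most $Q$ such that $\|3^jy\|\ge\frac16$ for at most a proportion $\eta$ of $j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The number is at most $\binom{\omega(a)+\lfloor\log_2Y\rfloor}{\omega(a)}$.

(2) Bound it by $Y^{b+\ep}\prod_p(1-p^{-b-\ep})^{-1}$.

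(3) There are $O(f)$ primes with $f_p=f$, and all are $1$ modulo $f$. For the second claim, split the sum at $\Lambda^{1/\gamma}$.

(4) These points are determined by their first $n=\lceil2\log_3Q\rceil+1$ balanced digits, and multiplication by $3$ permutes them. So at least half of them have weight at most $2\eta n$ on those digits.
\end{proof}

By (3), for every $a\ge1/3$,
\begin{equation}\label{div}
\sum_{d\mid 9^m-1}d^{-0.35}\le\exp(O(m^{0.31})),\qquad \sum_{d\mid9^m-1,\ d>\exp(m^a)}d^{-0.355}\ll\exp(-cm^a).
\end{equation}

Put $C_H(y)=\prod_{0\le i<H}|\cos(\pi3^iy)|$ and $S_H(d)=\sum_{a\bmod d}C_H(a/d)^2$.

\begin{lem}\label{cos}
Let $3\nmid d$, $3^{j-1}\le d<3^j$ and $r=\lfloor H/j\rfloor$.
\begin{enumerate}
\item If $r\ge1$, then $C_H(a/d)\le0.87^r$ for $d\nmid a$, and $\sum_{a\bmod d}C_H(a/d)\le(1+2\cdot0.87^r)^j$. In particular there is $\kappa_0>0$ such that this sum is $\ll d^{0.01}$ for $d\le3^{\kappa_0H}$.
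\item If $d>3^H$, then $S_H(d)=d2^{-H}$. If $d\le2\cdot3^H$, then $S_H(d)\ll d^\gamma(3/4)^H+d^{2-3\gamma}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Distinct $a/d$ differ in their first $j$ balanced digits, and each non-zero digit gives a factor at most $\cos(\pi/6)<0.87$. This proves the first bound. For the second, H\"older's inequality gives $\sum_aC_H(a/d)\le\sum_aC_j(a/d)^r$.

(2) The first claim is Parseval's identity. For the second, let $i=j-1$ and $t=\min(H-i,i)$. Write $C_{i+t}=ABC$, where the three factors cover $t$, $i-t$ and $t$ consecutive indices. Then
$$
S_H(d)\le\Big(\sum_aA^4B^2\Big)^{1/2}\Big(\sum_aB^2C^4\Big)^{1/2}.
$$
By Parseval, each sum is $d$ times the collision probability modulo $d$ of a random $i$-digit ternary integer. Its digits are independent, $t$ of them have law $(\frac14,\frac12,\frac14)$, and the others are uniform on $\{0,1\}$. As $3^i\le d$, each sum equals $d(3/8)^t2^{t-i}$. The two possible values of $t$ give the two terms.
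\end{proof}

Let $P$ be uniform among the integers with $m$ ternary digits in $\{0,1\}$, and let $3\nmid d$. Then, uniformly in $a$,
\begin{equation}\label{equi}
\Pr(P\equiv a\bmod d)=\begin{cases}O(d^{-\gamma}),& d\le3^{m+1};\\ O(d^{-0.99}),& d\le3^{\kappa_0m};\\ 1/d+O(\exp(-cm^{0.6})),& d\le\exp(2m^{0.4}).\end{cases}
\end{equation}
For the first line, condition on all but the lowest $\log_3d$ digits. The other two follow from Lemma \ref{cos}(1).

\section{A counting lemma}

Let $\Q(T)=\{q\le T:\ 3\nmid q,\ N_q>0\}$. This section proves the following.

\begin{lem}\label{count}
For all $\ep>0$ and $V\ge1$,
$$
\sharp\{q\in\Q(T):N_q\ge V\}\ll_\ep T^\ep\,(TV^{-1/\gamma})^{1/2}.
$$
\end{lem}

\subsection{Sums of points of $\K$}
For a closed arc $I\subset\T$, call a periodic point $y$ \emph{$(I,\eta)$-thin} if $\E_j\1_I(3^jy)\le\eta|I|$.

\begin{lem}\label{thin}
Given $r\in\N$ and $\eta>0$, there is a finite set $\mathcal I$ of arcs with the following property. Let $X_1,\dots,X_r$ be independent periodic points of $\K$ with the same $\sigma$-invariant law. Then, for some $I\in\mathcal I$, their sum is $(I,\eta)$-thin with probability at least $1-\eta$.
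\end{lem}
\begin{proof}
We show that $\nu^{*r}$ is singular for every $\sigma$-invariant probability measure $\nu$ on $\K$. Then some closed arc has $\nu^{*r}(I)<\eta^2|I|$, which is an open condition on $\nu$. Compactness gives $\mathcal I$, and Markov's inequality finishes the proof.

Suppose that $\nu^{*r}$ is not singular. Then there is $B\subset\K^r$ of positive measure such that the sum map sends $\nu^{\otimes r}|_B$ to an absolutely continuous measure. Let $\K_\rho$ be the set of $x$ for which $\{a:\sin(\pi\sigma^ax)<\rho\}$ has density at most $1/(4r)$. By the ergodic theorem, almost every $x\notin\{0,1\}$ lies in some $\K_\rho$. So we may assume that $B\subset\prod E_i$, where $E_i\in\{\{0\},\{1\},\K_\rho\}$ for a fixed $\rho<1$.

Given $\ep>0$, choose $B_i\subset E_i$ such that $B$ fills a proportion $1-\ep$ of $\prod B_i$. Let $\nu_i$ be $\nu$ conditioned on $B_i$. The digits are even, so $\e(3^ax/2)=\e(\sigma^ax/2)$ on $\K$. The Riemann--Lebesgue lemma therefore gives
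$$
\limsup_{a\to\infty}\prod_i\Big|\int\e(\sigma^ax/2)\,d\nu_i\Big|\le\ep .
$$
If $E_i$ is a point, the $i$-th factor is $1$. Otherwise the integrand has non-negative imaginary part $\sin(\pi\sigma^ax)$, so the factor is at least $\rho/2$ outside a set of $a$ of upper density at most $1/(2r)$. Taking $\ep<(\rho/2)^r$ gives a contradiction.
\end{proof}

By the Erd\H os--Tur\'an inequality there are $h_0,\delta>0$, depending only on $r$ and $\eta$, such that for probability measures $\nu$ on $\T$ and $I\in\mathcal I$,
\begin{equation}\label{et}
\nu(I)\le|I|/2\ \Longrightarrow\ \max_{1\le h\le h_0}|\widehat\nu(h)|\ge\delta .
\end{equation}

\subsection{A sparse set of primes}
For a set of primes $\P$, let $q_\P$ be the largest divisor of $q$ composed of primes in $\P$.

\begin{lem}\label{classes}
For $\ep>0$ and large $T$, the set $\Q(T)$ splits into at most $T^\ep$ classes with the following property. Each class has a set of primes $\P$, with $O_\ep(Y^{1/2+\ep})$ members up to $Y$ for all $Y$, such that $q\mapsto q_\P$ is injective on the class.
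\end{lem}
\begin{proof}
Choose, in this order, $r$ large, $\eta$ small, $h_0$ and $\delta$ as in \eqref{et}, $\rho$ small and $\kappa$ small.

\emph{Step 1: a chain of periods.} Let $q\in\Q(T)$, and let $L$ be the order of $3$ modulo $q$. Some orbit of denominator $q$ avoids $(\frac13,\frac23)$. So Theorem \ref{bou} and the Erd\H os--Tur\'an inequality give $L\le T^{o(1)}$. For $t'\mid t$ put
$$
q[t,t']=\gcd(q,3^t-1)/\gcd(q,3^{t'}-1).
$$

Descend from $t=L$ to $t=1$ by steps $t\to t/l$, with $l$ prime. Call a prime $p\mid q$ \emph{exceptional} for such a step if $l\mid e_p$, $e_p\mid t$ and $\omega(e_p)<\kappa^2\omega(t)$. Averaging over the primes $l\mid t$, we can choose $l$ so that the exceptional primes have product at most $T^{\kappa^2}$.

Call the step \emph{heavy} if $q[t,t/l]>T^\kappa$. There are at most $1/\kappa$ heavy steps. Merge the other steps into \emph{light} steps $t\to t'$ with $q[t,t']\le T^{2\kappa}$, so that at most $3/\kappa$ steps remain in all.

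Classify $q$ by this labelled chain, and by the part of $q$ composed of the primes $l$ and the exceptional primes of the heavy steps. By Lemma \ref{el}(1) there are at most $T^{\kappa+o(1)}$ classes. For a class, put
$$
\P=\bigcup_{t\to t/l\ \text{heavy}}\big\{p:\ e_p\mid t,\ \omega(e_p)\ge\kappa^2\omega(t)\big\}.
$$
If one of these sets contains a prime up to $Y$, then $\omega(t)=o(\log Y)$, so $t$ has $Y^{o(1)}$ divisors up to $Y$. Each order $e$ belongs to at most $\min(Y/e,2e)\le2\sqrt Y$ primes up to $Y$. Thus $\P$ is as sparse as required.

A prime dividing $q[t,t/l]$ either equals $l$ or satisfies $l\mid e_p\mid t$. So within a class, $q_\P$ determines $q[t,t']$ for all heavy steps. Let $\Q'$ be a subset of a class on which these numbers are constant. It suffices to show that $\sharp\Q'\le T^{6/r}$, since we can then subdivide the classes.

\emph{Step 2: passing to sums.} Choose $q_1,\dots,q_r$ independently and uniformly in $\Q'$. Let $X_i\in\K$ be uniform among the fractions of denominator $q_i$, and let $S=\sum X_i\bmod1$. For $Z=\gcd(q_i,q_j)$ with $i\neq j$, independence and the divisor bound give
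$$
\Ent(Z)\le\Ent(Z\mid q_i)+\Ent(Z\mid q_j)=o(\log T).
$$
Every prime factor of $q_1\cdots q_r$ divides either one of these gcds or the denominator of $S$. By Lemma \ref{el}(1),
$$
r\log\sharp\Q'\le\Ent(S)+o(\log T).
$$
Now $S$ has at most $T^{2r}$ values, and it is $(I,\eta)$-thin with probability at least $1-\eta\ge1-1/r$. So it is enough to show that $S$ has $O(T^3)$ thin values.

\emph{Step 3: counting thin values.} For such a value $y$ and $t\mid L$, define
$$
A_t(j)=\big(\E_i\,\e(h3^{j+ti}y)\big)_{1\le h\le h_0},\qquad j\in\Z/L\Z.
$$
Then $A_{t'}$ is the orthogonal projection of $A_t$ onto the $t'$-periodic functions. In the normalized $L^2$ norm, $\sum\|A_t-A_{t'}\|_2^2\le h_0$, the sum being over the steps of the chain. Thus all but $h_0/\rho^2$ steps are \emph{stable}, meaning that $\|A_t-A_{t'}\|_2\le\rho$. At the cost of a factor $O(1)$, fix the set of stable steps.

We reveal $(3^t-1)y$ along the chain. It is $0$ for $t=L$, and it leaves two choices for $y$ when $t=1$. Suppose that $y$ and $y+z$ are values with $(3^t-1)z=0$, and put $u=(3^{t'}-1)z$. The denominator of $u$ divides the least common multiple of $q[t,t']$ over $2r$ members $q$ of $\Q'$. So a heavy step offers at most $q[t,t']$ choices, and all heavy steps together offer at most $T$. At a light step, $u$ has denominator at most $T^{4r\kappa}$. So the unstable light steps offer at most $T^{8r\kappa h_0/\rho^2}\le T$ choices.

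Consider a stable light step. Passing from $y$ to $y+z$ multiplies the $h$-th coordinate $A_t^h(j)$ by $\e(h3^jz)$. For both points, translating $j$ by $t'$ changes $A_t$ by at most $2\rho$ in norm. Hence
$$
\E_j\sum_{h\le h_0}|A_t^h(j)|^2\,|\e(h3^ju)-1|^2\le16\rho^2 .
$$
By thinness and \eqref{et}, $\max_h|A^h_t(j)|\ge\delta$ outside a proportion $2\eta$ of $j$. As $\rho$ is small, $\|3^jh_0!\,u\|<\frac16$ outside a proportion $3\eta$ of $j$. By Lemma \ref{el}(4), the step offers $\ll T^{O(r\kappa\sqrt\eta)}$ choices. All such steps together offer $\ll T^{O(r\sqrt\eta)}\le T$.
\end{proof}

\subsection{Proof of Lemma \ref{count}}
Let $\ep$ be small and $T$ large. Constants in expressions $O(\ep)$ are absolute. Fix a class from Lemma \ref{classes}. Fix also the part of $q$ composed of primes with $e_p<p^\ep$ or $p<p_0$, where $p_0=p_0(\ep)$ is chosen last. There are $O(Y^{2\ep})$ such primes up to $Y$, so this costs $O(T^{3\ep})$ choices. Remove these primes from $\P$. It remains to count the numbers $d=q_\P$ for which $N_q\ge V$.

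\emph{Step 1: a sum with large entropy.} Let $X\in\K$ be uniform among the fractions of denominator $q$, and let $n$ be least with $3^n>T$. As a $3$-adic integer, $-X$ has digits $\xi_1,\xi_2,\dots\in\{0,2\}$, obtained by reading the period backwards. The first $n$ of them determine $X$. So $\Ent(\xi_i\mid\xi_1,\dots,\xi_{i-1})\ge\ep$ for at least $(\log V-\ep n)/\log2$ indices $i\le n$.

Add $r=r(\ep)$ independent copies of $-X$, and condition on the lower digits of all summands. The $i$-th digit of the sum is then a known carry plus a sum of $r$ independent elements of $\Z/3\Z$. At the above indices, each element has conditional entropy at least $\ep/2$ with probability at least $\ep/2$. So the digit has conditional entropy at least $\log3-\ep$ if $r$ is large.

Write the sum of the $r$ copies of $X$ as $a/q$ modulo $1$, with $a\in\Z/q\Z$. The law of $a$ is invariant under multiplication by $3$. Since $a$ determines the sum up to $r+1$ choices,
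\begin{equation}\label{ent}
\Ent(a)\ge\gamma^{-1}\log V-O(\ep\log T).
\end{equation}

\emph{Step 2: saturating primes.} Go from $q/d$ to $q$ by steps $b\to bp$, with $p$ prime. For such a step, let $\Gamma$ be the event that $a\bmod bp$ takes a value whose conditional probability, given $a\bmod b$, is at most $p^{-\ep}$. Call the step \emph{active} if $\Pr(\Gamma)\ge\ep$. For an inactive step,
$$
\Ent(a\bmod bp\mid a\bmod b)\le\ep\log p+\Pr(\Gamma)\log\frac p{\Pr(\Gamma)}\le3\ep\log p.
$$
Write $d=d'd''$, where $d''$ is the product of the prime powers $p^k\,\|\,d$ all of whose steps are active. By \eqref{ent}, the radical of $d'$ is at most $T^{1+O(\ep)}V^{-1/\gamma}$. Lemma \ref{el}(1),(2) show that $d'$ has $\ll T^{O(\ep)}(TV^{-1/\gamma})^{1/2}$ possible values. It remains to prove that each $d'$ admits only $T^{O(\ep)}$ values of $d''$.

Consider an active step, and condition on $\Gamma$. Let $a,a'$ be conditionally independent copies given the class modulo $b$, and put $\zeta=(a-a')/b\in\Z/p\Z$. The law of $\zeta$ is invariant under multiplication by $3$, and $\Pr(\zeta=0)\le p^{-\ep}/\ep$. By Theorem \ref{bou}, its non-trivial Fourier coefficients are at most $p^{-\delta_1}$, where $\delta_1=\delta_1(\ep)>0$. So a sum of at least $1/\delta_1$ independent copies of $\zeta$ vanishes with probability at most $2/p$.

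Let $a^*=a_1+\dots+a_u$ be a sum of independent copies of $a$. Take $u=u(\ep)$ so large that, with probability at least $1-\ep$, at least $1/\delta_1$ summands lie in $\Gamma$. Condition on which summands do, and on all the $a_i\bmod b$. Entropy is at least minus the logarithm of the collision probability, so Jensen's inequality gives
$$
\Ent(a^*\bmod bp\mid a^*\bmod b)\ge(1-\ep)\log(p/2)\ge(1-2\ep)\log p.
$$
Conditioning on less can only increase entropy, so the chain rule yields
$$
\Ent(a^*\bmod d''\mid a^*\bmod q/d)\ge(1-2\ep)\log d''.
$$

Put $\beta(y)=\E_j\e(3^jy)$. By Lemma \ref{thin} and \eqref{et}, with probability at least $1-\ep$ some $h\le h_0$ has $|\beta(ha^*/q)|\ge\delta$. Here $h_0$ and $\delta<1$ depend only on $\ep$. Take $p_0>h_0$, so that $h$ is prime to $d$. Fixing suitable values of $h$ and of $a^*\bmod q/d$, we find a periodic $y_0$ such that
\begin{equation}\label{many}
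\{y\in y_0+\tfrac1d\Z:\ |\beta(y)|\ge\delta\}\ \text{ meets at least $T^{-O(\ep)}d''$ cosets of $\tfrac1{d'}\Z$ in $\T$.}
\end{equation}

\emph{Step 3: the divisor bound.} Let $k=\lceil\ep\log T/\log(1/\delta)\rceil$ and $W=3^{i_1}+\dots+3^{i_k}$. The exponents are independent and uniform in $[0,Bk)\cap\Z$, where $B=B(\ep)$ is a large integer.

A multiset of $k$ powers of $3$ with a given sum arises from the ternary expansion of that sum by repeatedly splitting a term into three. It is described by at most $2k$ decisions whether or not to split. So every value of $W$ has probability at most $4^kk!/(Bk)^k\le T^{-3}$.

Let $W'$ be a conditionally independent copy of $W$ given $W\bmod d'$, and put $U=W-W'$. The law of $U$ depends only on $d'$. We have $d'\mid U$, $|U|\le T^{O_\ep(1)}$ and $\Pr(U=0)\le d'T^{-3}\le T^{-2}$. By Jensen's inequality,
$$
\E_j\,\E\,\e(3^jUy)\ \ge\ \E_j\big|\E\,\e(3^jWy)\big|^2\ \ge\ |\beta(y)|^{2k}.
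$$
The left side is constant on cosets of $\frac1{d'}\Z$, and its mean over $y_0+\frac1d\Z$ is at most $\Pr(d\mid U)$. So \eqref{many} gives $\Pr(d\mid U)\ge T^{-O(\ep)}$. On the other hand,
$$
\sum_{d\le T}\Pr(d\mid U)\le T\,\Pr(U=0)+\max_{U\ne0}\tau(|U|)\le T^{o(1)}.
$$
Thus $d''$ has at most $T^{O(\ep)}$ values.\qed

\section{Rational numbers in $\K$}

\subsection{Denominators with many numerators}

\begin{lem}\label{rigid}
There is $c>0$ such that for large $n$, $3^{-1/2}\le\alpha\le1-3^{-n/4}$ and $t\in\R$, the set $\{x\in\K:\alpha x+t\in\K\}$ meets at most $2^{(1-c)n}$ cylinders of order $n$.
\end{lem}
\begin{proof}
Let $\mathcal N_i$ be the largest number of cylinders of order $i$ met, as $t$ varies. The image of such a cylinder meets at most one cylinder of order $i$, so $\mathcal N_{i+i'}\le\mathcal N_i\mathcal N_{i'}$. It suffices to find $i\le n$ with $\mathcal N_i\le2^{(1-2c)i}$. Let $3^{-r}\le1-\alpha<3^{1-r}$.

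Suppose that $r$ is bounded. The inclusion $\alpha\K+t\subset\K$ is impossible, since the left side has diameter greater than $1/3$ and gaps shorter than $1/3$. By compactness, $\mathcal N_i<2^i$ for some bounded $i$.

Suppose that $r$ is large. Let $P,P^*$ be the integers formed by the first $2r$ digits of $x$ and of $\alpha x+t$, and let $P_1$ be formed by the first $r$ digits of $x$. Then
$$
P^*-P=3^{2r}t-3^r(1-\alpha)P_1+O(1).
$$
So $P_1$ and the last $r$ balanced ternary digits of $(P^*-P)/2$ determine each other up to $O(1)$ choices. If those digits have weight $w$, they prescribe $w$ of the last $r$ digits of $P$. By the Cauchy--Schwarz inequality,
$$
\mathcal N_{2r}\ll2^r\cdot2^{r/2}\Big(\sum_{\{0,\pm1\}^r}4^{-w}\Big)^{1/2}=(2\sqrt3)^r .
$$
Since $2\sqrt3<4$, we may take $i=2r$.
\end{proof}

\begin{lem}\label{inv}
For each $\kappa>0$ there is $\eta>0$ with the following property. Every large $q$ with $3\nmid q$ and $N_q\ge q^{\gamma-\eta}$ has the form $q=E(3^m-s)/D$, where $s=\pm1$ and $D,E\le3^{\kappa m}$ are coprime.
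\end{lem}
\begin{proof}
Let $A$ be the set of fractions of denominator $q$ in $\K$. Let $3^{n-1}\le2q<3^n$, $\sharp A=\delta2^n$ and $k=\lfloor\kappa_1n\rfloor$, where $\kappa_1$ is small in terms of $\kappa$. Any $n$ consecutive digits determine an element of $A$. The first $n$ entries of the difference string determine an element of $A-A$.

At least $\delta^22^{n+k}$ pairs $(x,x')\in A^2$ agree in their first $n-k$ digits. For $y=x-x'$, let $w$ and $w'$ be the weights of the difference string on $(n-k,n]$ and $(n,2n-k]$. Then $y$ comes from at most $2^{n-w-w'}$ pairs, and $\sum_y2^{-w}\le2^k$. Hence at least $\delta^22^{k-1}$ of the differences have $w'\le\log_2(2/\delta^2)=O(\eta n)$.

If $\eta$ is small, two of their strings agree on $(n,2n-k]$. Subtracting these two differences gives $v/q$, where $3^nv\equiv u\pmod q$ and $0<|u|,|v|\le3^k$. Multiply $u$ or $v$ by a power of $3$ and adjust the signs. We obtain
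$$
s3^mv\equiv u\pmod q,\qquad |m-n|\le k+1,\qquad 0<u,v\le3^{k+1},\qquad 3^{-1/2}\le u/v\le3^{1/2}.
$$

Let $x\mapsto x^*$ be the permutation of $A$ with $x^*\equiv s3^mx\pmod1$. Then $vx^*-ux$ is an integer in $[-u,v]$. So there is $t$ such that $x^*=(u/v)x+t$ for at least $3^{-k-2}\sharp A$ elements $x$. If $u\neq v$, this contradicts Lemma \ref{rigid}, applied to the map or its inverse. Thus $u=v$ and $q\mid v(3^m-s)$. Take $E=q/\gcd(q,3^m-s)$, which divides $v$. Then $D\ll3^{2k}$.
\end{proof}

\subsection{Regular denominators}
For $m\ge1$ and $s=\pm1$ put
$$
M=M^*=\frac{3^m-1}2\quad(s=1),\qquad M^*=3^m+1,\ \ M=\text{the odd part of }M^*\quad(s=-1).
$$
Let $w\in\{0,2\}^m$ represent the integer $2P$, and let $\bar w$ be obtained by interchanging $0$ and $2$. We attach to $w$ the point
$$
[w^\infty]=P/M^*\quad(s=1),\qquad [(w\bar w)^\infty]=(2P+1)/M^*\quad(s=-1).
$$
Its reduced denominator is $M^*/\Delta(w)$, where $\Delta(w)=\gcd(P,M)$ or $\gcd(2P+1,M)$ respectively. Every fraction in $\K$ with denominator $M^*/D>1$, $D\mid M$, arises in this way.

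For $d\mid M$, the condition $d\mid\Delta$ prescribes one class of $P$ modulo $d$. So \eqref{div} and \eqref{equi} give, for uniform $w$,
\begin{equation}\label{tail}
\E\big[\tau(\Delta)^2;\ \Delta>\exp(m^{0.4})\big]\ll\exp(-cm^{0.4}).
\end{equation}

Call $3^\ell M^*/D$ \emph{regular} if $\ell\ge0$, $D\mid M$, $D\le\exp(m^{1/3})$ and $m\ge m_0$, where $m_0$ is a large constant. A regular denominator determines $(\ell,m,s,D)$. Indeed, two representations would make $M^*/D$ divide $3^{|m-m'|}-ss'$ with $|m-m'|\ll m^{1/3}$.

Apply M\"obius inversion. Use the third line of \eqref{equi} for moduli up to $\exp(m^{0.4})$, and the first line with \eqref{div} for larger moduli. For regular $q=M^*/D$ this gives
\begin{equation}\label{Nq}
N_q=2^m\Big(\frac{\phi(M/D)}M+O\big(\exp(-cm^{0.4})\big)\Big).
\end{equation}

\begin{pro}\label{irr}
The sum of $N_qq^{-\gamma}$ over the irregular $q$ prime to $3$ converges.
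\end{pro}
\begin{proof}
Fix a small $\kappa<\kappa_0$ and take $\eta$ from Lemma \ref{inv}. Split $q$ and $N_q$ into dyadic ranges. Since $\gamma>1/2$, Lemma \ref{count} shows that the sum of $N_q$ over $q\in\Q(T)$ with $N_q<q^{\gamma-\eta}$ is $\ll T^{\gamma-\eta(1-1/(2\gamma))+\ep}$. So these $q$ contribute a finite amount.

The remaining large $q$ have the form $E(3^m-s)/D$ of Lemma \ref{inv}. Fix $(m,s)$. If $E=1$, the fractions come from words with $\exp(m^{1/3})<\Delta\le3^{\kappa m}$. By \eqref{equi} and \eqref{div}, they contribute $\ll\sum\Delta^{\gamma-0.99}\ll\exp(-cm^{1/3})$.

Let $E>1$. For $x\in\K$ of denominator $q$, define $x^*\equiv s3^mx$ as before. Then $y=x^*-x\in(-1,1)$ has denominator $E$. Let $w$ be the weight of the first $m$ entries of its difference string.

If $2P$ is the integer formed by the first $m$ digits of $x$, then $(3^m-s)x$ equals $2P+y$ or $2P+1-y$. So, given $y$ and $D$, the integer $P$ determines $x$, lies in at most two classes modulo $D$, and has $w$ prescribed digits. The number of such $x$ is therefore
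$$
\ll2^m\min(2^{-w},D^{-0.99})\le2^m2^{-w/1000}D^{-0.989}.
$$
We multiply by $q^{-\gamma}\asymp2^{-m}(D/E)^\gamma$ and sum over $D\mid 3^m-s$. By \eqref{div}, the contribution is at most $\exp(O(m^{0.31}))\sum_yE^{-\gamma}2^{-w/1000}$.

Consider the $y$ with $3^{j-1}\le E<3^j$, so that $j\le\kappa m+1$. Let $c_0$ be a small absolute constant. Those with $w\ge c_0m$ contribute $\ll9^j2^{-c_0m/1000}$ to the last sum, which is exponentially small if $\kappa$ is small.

Each of the others has a window of length $2j+1$ and weight at most $2c_0(2j+1)$ among its first $m$ entries. This window and its position determine $y$ modulo $1$, so there are $\ll m3^{j/2}$ such $y$. Also $w\ge\lfloor m/j\rfloor$, because $\|3^iy\|\ge1/E$ for all $i$. Finally,
$$
\sum_jm\,3^{j/2}\,2^{-j}\,2^{-m/(1000j)}\ll\exp(-c\sqrt m).
$$
All these bounds are summable over $m$.
\end{proof}

\subsection{Growth of the counting function}
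Put $G(n)=2^{-n}N(3^n)$, which is non-decreasing by \eqref{pre}. For each $(m,s)$ put
$$
\lambda=\sum_{p\mid M}p^{\gamma-1},\qquad \varpi(D)=D^\gamma\frac{\phi(M/D)}M,\qquad F(Y)=\sum_{D\mid M,\ D\ge Y}\varpi(D).
$$
Then $D^{\gamma-1}/m\ll\varpi(D)\le D^{\gamma-1}$. Since $F(1)$ is the mean of $\gcd(a,M)^\gamma$ over $a\bmod M$, we have
\begin{equation}\label{lam}
\log F(1)\asymp\lambda\ll m^{0.31}.
\end{equation}
By \eqref{pre}, \eqref{div}, \eqref{Nq} and Proposition \ref{irr},
\begin{equation}\label{GF}
G(n)\asymp1+\sum_{m\le2n}\ \sum_{s=\pm1}F(3^{-n}M^*).
\end{equation}

\begin{lem}\label{grow}\
\begin{enumerate}
\item If $\lambda$ is large, then $1+F(Y/U)\ll U^\theta(1+F(Y))$ for all $U\ge1$, where $\theta=C/\log\lambda$ and $C$ is absolute.
\item For large $n$, $\log G(n)\ge(\log n)^{2.04}$ and $G(n+1)\ll G(n)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $\sum_{D\mid M}2^{\omega(D)}D^{\gamma-1}\le e^{O(\lambda)}$. So the $D$ with $\omega(D)>C_1\lambda$ contribute at most $1$ to $F$, for a suitable constant $C_1$. For any other $D$, the primes $p\mid M$ with $p\nmid D$ and $p\ge\lambda$ satisfy $\sum p^{\gamma-1}\ge\lambda-O(\lambda^\gamma)\ge\lambda/2$. Moreover $\varpi(Dp)\ge p^{\gamma-1}\varpi(D)$, and each product $Dp$ arises $O(\lambda)$ times. Hence $F(Y)\le1+O(F(\lambda Y))$. Now iterate.

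(2) Let $y=c\log n$, $x=y^{13/4}$ and $m=\prod_{l\le y}l^{\lfloor\log x/\log l\rfloor}$, the product being over primes. Then $m\le n$ if $c$ is small. By Theorem \ref{fri}, there are $\gg x/\log x$ primes $p\le x$ with $p-1\mid m$. So $\lambda\gg x^\gamma/\log x$ for the pair $(m,1)$. As $13\gamma/4>2.05$, the first claim follows from \eqref{lam} and \eqref{GF}. By (1) and \eqref{lam}, $1+F(Y/3)\ll1+F(Y)$ for every $(m,s)$. So $G(n+1)\ll G(n)+n\ll G(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The set $\mathcal D_m$ consists of the numbers $q=M^*/D$ with $D\mid M$ and $s=\pm1$, and only $q=2$ can occur for both signs. For either sign,
$$
2^m\frac{\phi(M/D)}M=\frac{2^{m+1}\phi(q)}{3^m-s}.
$$
Insert \eqref{Nq} into \eqref{pre}. Each of the following contributes $O(T^\gamma)$:
\begin{itemize}
\item the error terms in \eqref{Nq};
\item the irregular denominators, by Proposition \ref{irr};
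\item the terms of the stated series with $m<m_0$ or $D>\exp(m^{1/3})$, by \eqref{div};
\item the replacement of $3^m-s$ by $3^m$, by \eqref{div}.
\end{itemize}
This proves the formula. The two bounds follow from \eqref{lam}, \eqref{GF} and Lemma \ref{grow}(2).
\end{proof}

\section{Convergence and divergence parts}

The convergence part of Theorem \ref{t1} is the Borel--Cantelli lemma. The divergence part follows from a mean estimate.

\begin{pro}\label{mean}
Let $\psi:\N\to(0,1]$ be non-increasing. For every $A>0$ and every $Q$ with $\Psi(Q)\ge2$,
$$
\int|R(x,Q)-\Psi(x,Q)|\,d\mu(x)\ll_A\Psi(Q)(\log\Psi(Q))^{-A}.
$$
\end{pro}

\begin{proof}[Proof of Theorem \ref{t1} and Corollary \ref{c1}]
Let $a_i=\exp(i^{1/(A+1)})$, so that $a_{i+1}-a_i\ll a_i(\log a_i)^{-A}$. For each $i$, consider the least and the greatest $Q$ with $a_i\le\Psi(Q)<a_{i+1}$, if there are any. Apply Proposition \ref{mean} with exponent $3A+2$. At these $Q$, the error exceeds $a_i(\log a_i)^{-A}$ only on a set of measure $O(i^{-2})$. The Borel--Cantelli lemma handles these $Q$. Between them, $R(x,\cdot)$ is monotonic and $\Psi(x,\cdot)$ grows by $O(a_{i+1}-a_i)$. This proves the theorem.

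For the corollary we may assume that $\psi\to0$. Since $2N(3^n)\le N(3^{n+1})\ll N(3^n)$, its series converges if and only if $\sum_qN_qf(\psi(q))$ does. The convergence case is a covering argument. In the divergence case, apply Theorem \ref{t1} to $\min(1,f(\psi)^{1/\gamma})$, and then use Theorem \ref{mtp}.
\end{proof}

The rest of this section proves Proposition \ref{mean}.

\subsection{Discarding denominators}
We consider only $q\le Q$. Say that $q$ has \emph{level} $n$ if $3^{n-1}<q\le3^n$. At level $n$, write $G=G(n)$ and $\Omega_n=N(3^n)\psi(3^{n-1})^\gamma$. By Lemma \ref{grow}(2) and monotonicity, $\Omega_n\ll\min(3^n,\Psi(Q))$. Hence, for $B>1$,
\begin{equation}\label{negl}
\sum_nn^{-B}\Omega_n\ll\Psi(Q)(\log\Psi(Q))^{1-B}.
\end{equation}
We call an error at level $n$ \emph{negligible} if it is $O_B(n^{-B}\Omega_n)$ for every $B$. By Lemma \ref{grow}(2),
$$
\exp(-c\sqrt{\log G})\ll_Bn^{-B}.
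$$
We may assume that $n$ is large. Define $k=k(q)$ by $3^{-k-1}<\psi(q)\le3^{-k}$. The denominator $q$ contributes $O(N_q2^{-k})$ to the integrals of both $R(x,Q)$ and $\Psi(x,Q)$.

By Proposition \ref{irr}, there are $O(2^n)$ irregular fractions at level $n$. They are negligible, and we discard them.

The regular denominators $q=3^\ell M^*/D$ of level $n$ form $O(n^2)$ \emph{blocks}, indexed by $(\ell,m,s)$. In a block,
$$
Y\le D<3Y,\qquad Y=3^{\ell-n}M^*,\qquad m\le n+O(n^{1/3}),\qquad N_q\ll2^n\varpi(D).
$$
We discard the blocks with $\sum_{Y\le D<3Y}\varpi(D)<G^{1/2}$, which are again negligible. Finally we discard the $q$ with $2^{k-n}>n^2G$, which contribute $O(\sum n^{-2})$ in total.

By \eqref{lam} and \eqref{GF}, a retained block has
\begin{equation}\label{ret}
\log G\ll\lambda\ll m^{0.31},\qquad F(Y)\ll G.
\end{equation}
In particular the exponent $\theta$ of Lemma \ref{grow} is $o(1)$.

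A retained block also has $Y\ge G^{10}$. Otherwise Lemma \ref{grow}(1) gives $F(1)\ll G^2$, so $\lambda\ll\log G$. Then Lemma \ref{el}(3) gives
$$
\sum_{D\mid M,\ D<3Y}D^{\gamma-1}\le(3Y)^{0.01}\exp(O(\lambda^{0.99}))<G^{1/2},
$$
a contradiction. Put $b=\ell+m$. Since $Y\asymp3^{b-n}$, every retained $q$ satisfies
\begin{equation}\label{free}
2^{k-n}\le n^2G,\qquad b-k\ge\log G .
\end{equation}
A \emph{class} is the set of retained $q$ in a block with a given value of $k$. There are $O(n^3)$ classes at level $n$.

\subsection{Sums over common divisors}
Fix a retained block. In this subsection $g$, $D$ and $t$ run over divisors of $M$. Put
$$
\Pi(g)=\frac1G\sum_{Y\le D<3Y}\ \sum_{t:\ g\mid Dt}\frac{D^{\gamma-1}}t .
$$

\begin{lem}\label{gcd}
One has $\Pi(1)\ll n^2$. For $H\ge b-k$ and $Z\ge\exp\sqrt{\log G}$,
\begin{align}
\sum_{g>Z}\Pi(g)^2g^{0.01}&\ll Z^{-0.01},\label{ga}\\
\sum_{Z<g\le2\cdot3^H}\Pi(g)^2S_H(g)&\ll\min(Z,G)^{-c},\label{gb}\\
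\sum_{g>2\cdot3^H}\Pi(g)^2S_H(g)&\le G^{-1+o(1)}2^{b-n-H}.\label{gc}
\end{align}
\end{lem}
\begin{proof}
We first claim that
\begin{equation}\label{Theta}
\sum_gg^{-0.7}\le\exp\big(O((\log G)^{0.48})\big),\qquad \Theta:=\sum_gg^{-1/2+\theta}\le G^{o(1)} .
\end{equation}
For $m'<n$, the primes with $f_p\mid m'$ have $\sum p^{\gamma-1}\ll\log G$, by \eqref{lam} and \eqref{GF}. This applies to $m'=m/l$ for every prime $l\mid m$. We split the primes $p\mid M$ into three ranges.

\emph{The range $f_p\le\sqrt m$.} Choose a prime power $l^a\,\|\,m$ with probability $\log l^a/\log m$. Then $f_p\mid m/l$ with probability at least $1/2$. So these primes have $\sum p^{\gamma-1}\ll\log G$. By Lemma \ref{el}(3), they have $\sum p^{-0.7}\ll(\log G)^{0.48}$ and $\sum p^{-0.49}=o(\log G)$.

\emph{The range $\sqrt m<f_p<m$.} Here $\sum p^{-0.7}\ll\tau(m)m^{-0.2}\ll1$. Also
$$
\sum p^{-0.49}\le m^{-0.06}\sum p^{\gamma-1}\ll m^{-0.06}\omega(m)\log G=o(\log G).
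$$

\emph{The range $f_p=m$.} Here $\sum p^{-1/2+\theta}\ll\min(m^{2\theta},m^{-0.12}\lambda)\ll1$, because $\theta\ll1/\log m$ when $\lambda>m^{0.12}$.

This proves \eqref{Theta}. Now let $\Phi(U)=\sum_{U\le D<3U}D^{\gamma-1}$. Lemma \ref{grow}(1), \eqref{ret} and the definition of $\Theta$ give
\begin{equation}\label{Phi}
\Phi(Y/U)\ll nGU^\theta\quad(U\ge1),\qquad \Phi(U)\ll\Theta U^{\gamma-1/2-\theta}\quad(U>0).
\end{equation}
Sort the $D$ by $g_0=\gcd(g,D)$, and use $\sum_t1/t\ll n$. We get
\begin{equation}\label{conv}
\Pi(g)\ll\frac nG\sum_{g_0g_1=g}g_1^{-1}g_0^{\gamma-1}\Phi(Y/g_0)\ll n^2g^{-0.365}.
\end{equation}
So the left side of \eqref{ga} is $\ll n^4Z^{-0.02}\sum_gg^{-0.7}$. This gives \eqref{ga}, by \eqref{Theta} and Lemma \ref{grow}(2).

Let $a\in\{\gamma,1\}$. Apply Minkowski's inequality to the first bound in \eqref{conv}, and then the second bound in \eqref{Phi}:
\begin{align*}
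\sum_g\Pi(g)^2g^a&\ll\frac{n^2\Theta^2}{G^2}\sum_{g_0<3Y}g_0^{2\gamma-2+a}\Phi(Y/g_0)^2\\
&\ll\frac{n^2\Theta^4}{G^2}\,Y^{a+\gamma-1}\sum_{g_0<3Y}g_0^{\gamma-1}(g_0/Y)^{2\theta}.
\end{align*}
Split the last sum into $O(n)$ triadic ranges. By the first bound in \eqref{Phi}, it is $\ll n^2G$. Hence
\begin{equation}\label{mom}
\sum_g\Pi(g)^2g^a\le G^{-1+o(1)}Y^{a+\gamma-1}.
\end{equation}
With $a=1$ and Lemma \ref{cos}(2), this is \eqref{gc}.

In \eqref{gb}, the range $g\le3^{\kappa_0H}$ is covered by Lemma \ref{cos}(1) and \eqref{ga}. Larger $g$ exceed $G^{\kappa_0}$, and for them we use Lemma \ref{cos}(2). The term $g^{2-3\gamma}$ contributes $\ll n^4\sum_{g>G^{\kappa_0}}g^{-0.62}\ll G^{-c}$, by \eqref{conv} and \eqref{Theta}. By \eqref{mom} and \eqref{free}, the term $g^\gamma(3/4)^H$ contributes at most
$$
G^{-1+o(1)}(Y/3^H)^{2\gamma-1}\le G^{1-1/\gamma+o(1)}\ll G^{-1/2}.\qedhere
$$
\end{proof}

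\subsection{Sieving}
Given $(\ell,m,s)$, a word $v\in\{0,2\}^b$ defines a rational $r(v)$. It consists of the first $\ell$ digits of $v$, followed by the periodic point attached to the last $m$ digits. Let $P(v)$ and $\Delta(v)$ refer to these last $m$ digits.

Let $\V$ be the set of $v$ for which $r(v)$ has prelength $\ell$. For $\ell\ge1$ this is a single condition relating $v_\ell$ and $v_b$. For $v\in\V$, the denominator of $r(v)$ is $3^\ell M^*/\Delta(v)$. All words of length $b-1$ have the same number of extensions in $\V$.

Let $q=3^\ell M^*/D$ be retained, and put $j=\lfloor\frac14\log G\rfloor$. Let $\chi_q(x,v)$ be the indicator that $v\in\V$ and that the truncations of $x$ and $v$ to $k+j$ digits differ by less than $\psi(q)$. It vanishes unless $x$ and $v$ share their first $k$ digits.

For $v\in\V$, the function $\chi_q(\cdot,v)$ agrees with the indicator of $B(r(v),\psi(q))$ outside a set of measure $O(2^{-k-j})$. Since $k+j<b$, we also have
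$$
\sum_v\chi_q(x,v)=\sharp\V\cdot\big(\mu(B(x,\psi(q)))+O(2^{-k-j})\big).
$$

An \emph{index} is a pair $\alpha=(q,t)$ with $q$ retained, $t\mid M/D$ and $d:=Dt\le\exp(m^{0.4})$. Put
$$
X_\alpha(x)=\sum_v\Big(\1_{d\mid\Delta(v)}-\frac1d\Big)\chi_q(x,v),\qquad z_\alpha=\frac{2^{b-k}}d .
$$
The sum $\xi_q(v)=\sum_t\mob(t)\1_{Dt\mid\Delta(v)}$ over these $t$ equals $\1_{\Delta(v)=D}$ unless $\Delta(v)>\exp(m^{0.4})$. In any case $|\xi_q(v)|\le\tau(\Delta(v))$. By \eqref{equi} and \eqref{tail},
$$
\sum_t\frac{\mob(t)}{Dt}=\frac{N_q}{\sharp\V}+O(\exp(-cm^{0.4})).
$$

So the contribution of $q$ to $R(x,Q)-\Psi(x,Q)$ is $\sum_t\mob(t)X_{(q,t)}$, up to an error of $L^1$ norm
$$
\ll N_q2^{-k-j}+2^{b-k}\exp(-cm^{0.4}).
$$
Since $D\le\exp(m^{1/3})$ and $\log G\ll m^{0.31}$, the sum of these errors over a level is negligible. By \eqref{negl}, it now suffices to prove that for every $B$,
\begin{equation}\label{var}
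\int\Big(\sum_\alpha\mob(t)X_\alpha\Big)^2d\mu\ll_B\Psi(Q)+\Big(\sum_nn^{-B}\Omega_n\Big)^2 .
\end{equation}

\subsection{Correlations}
Let $\alpha,\alpha'$ be indices, the data of $\alpha'$ being marked by primes. If $(\ell,m,s)=(\ell',m',s')$, define the diagonal term
$$
\Lambda_{\alpha\alpha'}=\sum_v\1_{d\mid\Delta(v)}\1_{d'\mid\Delta(v)}\int\chi_q(x,v)\chi_{q'}(x,v)\,d\mu(x).
$$
Otherwise put $\Lambda_{\alpha\alpha'}=0$. Then
$$
\sum_{\alpha,\alpha'}\mob(t)\mob(t')\Lambda_{\alpha\alpha'}=\sum_{\ell,m,s}\sum_v\int\Big(\sum_q\xi_q(v)\chi_q(x,v)\Big)^2d\mu\ll\Psi(Q).
$$
Indeed, if $\Delta(v)\le\exp(m^{0.4})$, only the denominator of $r(v)$ contributes to the inner sum. That sum has at most $\exp(m^{1/3})$ terms, so the other words are negligible by \eqref{tail} and the Cauchy--Schwarz inequality.

It remains to estimate
$$
\Xi=\frac1{z_\alpha z_{\alpha'}}\Big|\int X_\alpha X_{\alpha'}\,d\mu-\Lambda_{\alpha\alpha'}\Big|.
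$$
Put
\begin{gather*}
k_0=\min(k,k'),\qquad \ell_0=\max(\ell,\ell'),\qquad J=(\ell_0,k_0]\cap\Z,\qquad g=\gcd(d,d'),\\
\bar m=\max(m,m'),\qquad \bar G=\max(G,G'),\qquad Z_0=\exp\sqrt{\log\bar G}.
\end{gather*}

Let $x$ have law $\mu$. Let $v,v'$ be words of lengths $b,b'$ which copy the first $k,k'$ digits of $x$, their other digits being independent and uniform. Write $P=P(v)$ and $P'=P(v')$. Expanding the two congruence conditions gives
\begin{equation}\label{four}
\frac1{z_\alpha z_{\alpha'}}\Big|\int X_\alpha X_{\alpha'}\,d\mu\Big|\le\sum_{0<a<d}\ \sum_{0<a'<d'}\Big|\E\Big[\e\Big(\frac{aP}d-\frac{a'P'}{d'}\Big)\chi_q(x,v)\chi_{q'}(x,v')\Big]\Big| .
\end{equation}
Here $\chi_q\chi_{q'}$ depends only on the digits at the \emph{special} positions $(k,k+j]$, $(k',k'+j']$, $\ell$, $\ell'$, $b$, $b'$. Each digit on which it does not depend contributes a cosine factor.

The digits at positions in $J$ are common to $P$ and $P'$. The other digits of $P$ are independent of $P'$, and vice versa; call them \emph{private}. We distinguish three cases.

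\smallskip
(i) $\sharp J<\bar m/2$. Say $m=\bar m$. Since $j,j'\ll\bar m^{0.31}$, the private, non-special positions of $P$ contain an interval of length $\gg m$. By Lemma \ref{cos}(1), each term of \eqref{four} is $\ll\exp(-cm^{0.6})$. There are at most $\exp(2m^{0.4})$ terms. Also $\Lambda_{\alpha\alpha'}\le z_\alpha z_{\alpha'}dd'2^{-m/2}$. Hence $\Xi\ll Z_0^{-1}$.

\smallskip
In the other two cases $\sharp J\ge\bar m/2$. The numbers of private digits, $H=m-\sharp J$ and $H'=m'-\sharp J$, satisfy $H\ge b-k_0$ and $H'\ge b'-k_0$. The set $J$ contains no special position. By Lemma \ref{cos}(1), the pairs $(a,a')$ contribute $\ll\exp(-c\bar m^{0.6})$ in total, apart from the \emph{matched} pairs, for which
$$
3^{b-k_0}a/d\equiv3^{b'-k_0}a'/d'\pmod1 .
$$
The matched pairs are parametrized by $a/d\in\frac1g\Z/\Z$.

\smallskip
(ii) $\sharp J\ge\bar m/2$ and $g\le Z_0$. Say $G=\bar G$. The digits $v_i$ with $k+j<i<b$ are independent of everything else in \eqref{four}. By \eqref{free}, there are at least $\frac12\log G$ of them. Lemma \ref{cos}(1) then bounds the sum over the non-zero matched pairs by $O(Z_0^{-c})$. Also $\Lambda_{\alpha\alpha'}\ll z_\alpha z_{\alpha'}g2^{k_0-b}$ by \eqref{equi}. Hence $\Xi\ll Z_0^{-c}$.

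\smallskip
(iii) $\sharp J\ge\bar m/2$ and $g>Z_0$. The products involving the terms $1/d$ or $1/d'$ contribute $O(1)$ to $\Xi$. So $\Xi\ll1+dd'\,\Pr(\mathcal E)$, where $\mathcal E$ is the event that
$$
v\in\V,\quad v'\in\V',\quad d\mid\Delta(v),\quad d'\mid\Delta(v'),\quad (\ell,m,s,v)\ne(\ell',m',s',v').
$$

Suppose that $g>2\cdot3^{\max(H,H')}$; we claim that $\mathcal E$ is empty. We have $g\mid3^{|m-m'|}-ss'$ and $m-m'=H-H'$, so $(m,s)=(m',s')$. On $\mathcal E$, both $r(v)$ and $r(v')$ are multiples of $g/(3^{\ell_0}M^*)$, and this exceeds $3^{-k_0}$ because $\ell_0+m=k_0+H$. They also share their first $k_0$ digits. So they are equal, which forces $\ell=\ell'$ and $v=v'$. This proves the claim.

For other $g$, keep only the two congruences and expand them, now including the zero frequencies. Since $3^m\equiv\pm1\pmod g$, the private digits of $P$ carry, up to sign, $H$ consecutive powers of $3$ modulo $g$. The same holds for $P'$ with $H'$. Applying the Cauchy--Schwarz inequality to the matched pairs, we get
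\begin{equation}\label{iii}
\Xi\ll1+\sqrt{S_H(g)S_{H'}(g)}\ \1_{g\le2\cdot3^{\max(H,H')}} .
\end{equation}

\smallskip
Now sum over $\alpha,\alpha'$ in two given classes, which fixes $J$, $H$ and $H'$. The sum of $z_\alpha$ over the indices of a class with $g\mid d$ is $\ll\Omega_n\Pi(g)$. So cases (i) and (ii) contribute $\ll\Omega_n\Omega_{n'}(nn')^2Z_0^{-c}$ to $\sum z_\alpha z_{\alpha'}\Xi$.

Case (iii) contributes at most a constant times $\Omega_n\Omega_{n'}$ times the sum over $g>Z_0$ of $\Pi(g)\Pi'(g)$ multiplied by the right side of \eqref{iii}. We show that this sum is $\ll Z_0^{-c}$, using the Cauchy--Schwarz inequality throughout. Say $H\le H'$. The term $1$ is handled by \eqref{ga}, and the range $g\le2\cdot3^H$ by \eqref{gb}.

In the range $2\cdot3^H<g\le2\cdot3^{H'}$ we have $g>Z:=\max(G,Z_0)$. By \eqref{free} and the monotonicity of $G(\cdot)$,
$$
2^{b-n-H}\le2^{k_0-n}\le n^2\min(G,G').
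$$
So \eqref{gc} and \eqref{gb} bound the square of the sum over this range by a constant times
$$
G^{-1+o(1)}\min(G,G')\min(Z,G')^{-c}.
$$
If $G'\le G$, this is at most $G^{-c+o(1)}$. If $G'>G$, it is at most $G^{o(1)}Z^{-c}\le Z^{-c/2}$.

Thus each pair of classes contributes $\ll_B(nn')^{-B}\Omega_n\Omega_{n'}$ for every $B$. There are $O(n^3)$ classes at level $n$. This proves \eqref{var}, and with it Proposition \ref{mean}.\qed

\section{More words on monotonicity and the error term}

\subsection{Proof of Theorem \ref{t3}(1)}
For $i\ge1$, let $g=9^i-1$ and $h=3i$. An integer $u$ with $h$ ternary digits in $\{0,1\}$ can be written as $u_0+9^iu_1$, with $u_0<9^i$ and $u_1<3^i$. Then $u\equiv u_0+u_1\pmod g$. So these $8^i$ integers occupy at most $6^i$ classes modulo $g$.

Choose $B$ with $\phi(B)/B\le1/2$ and with all prime factors greater than $3^{2h}$. Choose $m$ very large, with $gB\mid M=(3^m-1)/2$. Let
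$$
\mathcal A_i=\{M/D:\ D\mid M,\ g\mid D,\ \gcd(D,B)>1\}.
$$
The fractions in $\K$ with these denominators are the $P/M$ with $g\mid P$ and $\gcd(P,B)>1$. By \eqref{equi}, there are at least $2^m/(4g)$ of them.

Take disjoint sets $\mathcal L_i$ of positive integers with $\sharp\mathcal L_i=\lceil g/7^i\rceil$. Put
$$
\psi(q)=3^{-(\ell+m-h)}\quad\text{for } q\in3^\ell\mathcal A_i,\ \ell\in\mathcal L_i,
$$
and $\psi(q)=3^{-q}$ for all other $q$. On $3^\ell\mathcal A_i$ we have $q\psi(q)\le3^{-h}$, so $q\psi(q)\to0$. Each $\ell\in\mathcal L_i$ contributes at least $8^i/(8g)$ to $\sum N_q\psi(q)^\gamma$. So this series diverges.

Suppose that $x$ lies in one of the balls belonging to $\ell\in\mathcal L_i$. Let $2P_0$ be the integer with digits $x_{\ell+1},\dots,x_{\ell+m-h}$. Then $3^hP_0\equiv-u\pmod g$ for some $u$ as above. By \eqref{equi}, such $x$ have measure at most $2\cdot6^i/g$. The sum over all $\ell$ and $i$ is $\ll\sum(6/7)^i$. The other $q$ also contribute a convergent series, so $\mu(\W(\psi))=0$.\qed

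\subsection{Proof of Theorem \ref{t3}(2)}
By Theorem \ref{t2}, $\Psi(Q)=Q^{\gamma/2+o(1)}$. Let $j$ be large and odd, and let $m=j^2$. Consider the $r\in\K$ whose digits at positions $j,2j,3j,\dots$ are $0,2,0,\dots$, and whose other digits repeat with period $m$. There are $2^{m-j}$ of them, and each satisfies $\sigma^mr-r=2/(3^j+1)$. Their denominators divide $(3^m-1)(3^j+1)$. By the divisor bound, one of these denominators $q$ has $N_q\ge2^{m-o(m)}$. Since $N_q\ll q^\gamma$, we have $q=3^{m+o(m)}$.

For every $r'\in\K$ of denominator $q$, the number $\sigma^mr'-r'$ has denominator $(3^j+1)/2$. Its difference string is therefore non-zero and has period $2j$. So the digits of $r'$ are constant along some residue class modulo $2j$.

If $|x-r'|<q^{-1/2}$, the same holds for the first $m/3$ digits of $x$. Such $x$ have measure $\ll j2^{-j/6}$, which is summable. So for almost every $x$ and all large $j$, the function $R(x,\cdot)$ does not change at $q$, while $\Psi(x,\cdot)$ jumps by $\gg N_qq^{-\gamma/2}\ge\Psi(q)^{1-o(1)}$. The error is thus at least half this jump at $Q=q$ or at $Q=q-1$.\qed

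\subsection{Proof of Theorem \ref{t4}}
The convergence case is the Borel--Cantelli lemma. Assume divergence, and ignore the pairs $(\ell,m)$ at which $\psi$ vanishes. Let $k=k(\ell,m)\ge0$ be least with $3^{-\ell-m-k}<\psi(3^\ell(3^m-1))$. Then $\sum2^{-k}=\infty$.

Let $E_{\ell,m}$ be the set of $x$ for which the word $x_{\ell+1}\cdots x_{\ell+m}$ is primitive and
\begin{equation}\label{lin}
x_i=x_{i+m}\quad(\ell<i\le\ell+k),\qquad x_\ell\ne x_{\ell+m}\quad(\text{if }\ell\ge1).
\end{equation}
Then $\limsup E_{\ell,m}\subset\W_{\rm int}(\psi)$. Regard \eqref{lin} as a system of independent affine equations over $\mathbb F_2$. The measure of $E_{\ell,m}$ is $\rho_m$ times that of the solution set, where $\rho_m$ is the proportion of primitive words of length $m$. One has $\rho_m\ge1/2$ and $\rho_m\to1$.

Suppose that $E_{\ell,m}\cap E_{\ell',m'}\ne\emptyset$ and that the two systems together are linearly dependent. Then some non-zero polynomial in $\mathbb F_2[t]$ is divisible by both $1+t^m$ and $1+t^{m'}$, and has all its exponents in $[\ell,\ell+m+k]\cap[\ell',\ell'+m'+k']$. So the intervals $(\ell,\ell+m+k]$ and $(\ell',\ell'+m'+k']$ share at least $m+m'-\gcd(m,m')$ positions.

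On these positions, a point of the intersection has periods $m$ and $m'$. By the theorem of Fine \& Wilf \cite{FW}, it has period $\gcd(m,m')$ there, and primitivity gives $m=m'$. If $\ell<\ell'$, then $\ell'\le\ell+k$, so $x_{\ell'}=x_{\ell'+m}$, contrary to \eqref{lin}. By symmetry $\ell=\ell'$. Hence distinct pairs satisfy
$$
\mu(E_{\ell,m}\cap E_{\ell',m'})\le(\rho_m\rho_{m'})^{-1}\mu(E_{\ell,m})\mu(E_{\ell',m'}).
$$

If the sum of $\mu(E_{\ell,m})$ over $m\ge m_1$ diverges for every $m_1$, the Chung--Erd\H os inequality gives the limsup set measure at least $\inf_{m\ge m_1}\rho_m^2$, which tends to $1$. Otherwise the sum diverges for a single $m$. Then $\limsup_\ell E_{\ell,m}$ is a tail event of positive measure, and so has measure $1$.\qed

\begin{rem}
The proof of Theorem \ref{t1} uses two numerical features of $\K$. Proposition \ref{irr} needs $\gamma>1/2$. The bound \eqref{gb} needs the collision probability $3/8$ in Lemma \ref{cos}, which leads exactly to the borderline exponent $1/2$ in \eqref{Theta}. We make no claim for other missing-digit sets.
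\end{rem}

\end{document}
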